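\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title[The zero dispersion limit for focusing NLS]{The zero dispersion limit for the focusing nonlinear Schr\"odinger equation with generic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for all times, the zero dispersion (or semiclassical) limit of the focusing cubic Schr\"odinger equation on the line, for WKB data whose amplitude has a Gaussian random component. This component may have any high Sobolev regularity, and any size which is not exponentially small. Although the formal limit is an ill posed elliptic system, the mass and momentum densities converge weakly, in probability. Their limits are given by an explicit concave maximization problem and depend continuously on the data. We deduce a maximum principle, and we show that for data with no phase the limit density does not move at all. The proof combines potential theory in the spectral plane with the approximate invariance of Gaussian measures under a Darboux transformation.
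\end{abstract}

\maketitle

\section{Introduction}

Let $\psi^\e$ solve the focusing cubic Schr\"odinger equation on the line, with a small parameter $\e>0$ and a WKB initial datum,
\begin{equation}\label{NLS}
i\e\partial_t\psi^\e+\frac{\e^2}{2}\partial_x^2\psi^\e+|\psi^\e|^2\psi^\e=0\ ,\qquad \psi^\e(0,x)=A^\e(x)\,e^{iS(x)/\e}\ .
\end{equation}
For data in $H^1(\R)$ the solution is global and its $L^2$ norm is conserved \cite{Ca03}. We want to find the weak limit of the density $|\psi^\e(t)|^2$ as $\e\to0$. Formally, the limit density $\rho$ and the limit velocity $u$ satisfy
\begin{equation}\label{Euler}
\partial_t\rho+\partial_x(\rho u)=0\ ,\qquad \partial_tu+u\partial_xu-\partial_x\rho=0\ .
\end{equation}
This system is elliptic where $\rho>0$, so the difficulty starts at $t=0$ rather than at a breaking time. Its Cauchy problem is ill posed outside the analytic class \cite{Me05}, and perturbations of \eqref{NLS} of wavelength $\e$ can grow like $e^{ct/\e}$.

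For integrable equations whose formal limit is hyperbolic, the theory goes back to Lax and Levermore \cite{LL83} for the Korteweg--de Vries equation, and to Jin, Levermore and McLaughlin \cite{JLM99} for the defocusing Schr\"odinger equation. For the Benjamin--Ono equation, G\'erard \cite{G23} removed all spectral assumptions on the data. He proved that every datum in $L^2\cap L^\infty$ has a zero dispersion limit for all times, that this limit depends continuously on the datum and obeys a maximum principle, and that it can be read off from the characteristics. Further developments are in \cite{Ba24, BGGM24, Ch25, GH26, Ma25} and in the survey \cite{GGM26}. In all these works the Lax operator is selfadjoint.

This is not so for \eqref{NLS}, and the known limits rely on analyticity. System \eqref{Euler} is justified for analytic data and short times \cite{G93, Th08}. Riemann--Hilbert methods go beyond the breaking time for special analytic data and for soliton ensembles \cite{KMM03, TVZ04, BT13}, and they also treat a square barrier \cite{JM14}. For data of finite smoothness there are spectral asymptotics \cite{HK21}, and numerical experiments which show a strong sensitivity to the failure of analyticity \cite{CM02}. To our knowledge, no limit has been identified, on any time interval, for data which are nowhere analytic.

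On the physical side, simulations show that a little noise turns a plane wave into a statistically stationary turbulent state \cite{AZ15}, which is well modelled by a gas of solitons \cite{Ge19}. The kinetic theory of such gases \cite{EK05, ET20, KT21} starts from a multisoliton or finite gap ansatz, not from the Cauchy problem. In this paper we prove that, with a little randomness in the amplitude, the Cauchy problem \eqref{NLS} has a zero dispersion limit for all times, with properties parallel to those found in \cite{G23}. We make no assumption on the shape of the data, and we do not use inverse scattering.

\subsection{Statement of the results}
Let $X^{r,m}$ be the space of complex valued functions with norm $\|\la x\ra^mA\|_{H^r}$, and set $X^r:=X^{r,r}$. We fix an integer $s\ge3$. The embedding of $X^{s+1}$ into $X^s$ is Hilbert--Schmidt. Hence, if $(h_j)$ is an orthonormal basis of $X^{s+1}$ viewed as a real Hilbert space, and $(g_j)$ are independent standard real Gaussian variables, the series
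$$\xi:=\sum_jg_jh_j$$
converges almost surely in $X^s$. Its law does not depend on the basis and charges every nonempty open subset of $X^s$.

Throughout the paper, $S$ is smooth and real, $u_0:=S'$, and $u_0'$ belongs to the Schwartz class $\mathcal S(\R)$. The amplitude in \eqref{NLS} is
\begin{equation}\label{data}
A^\e=A_0+\sigma_\e\xi\ ,\qquad A_0\in X^{s+1},\quad 0<\sigma_\e\le1,\quad \sigma_\e\to\sigma_0,\quad \e\log\sigma_\e\to0\ ,
\end{equation}
and its limit is $A:=A_0+\sigma_0\xi$. Two cases are of main interest. If $\sigma_\e$ is constant, the amplitude does not depend on $\e$ and is a typical element of $X^s$. If for instance $\sigma_\e=e^{-1/\sqrt\e}$, we have an arbitrary amplitude $A_0$ and a noise smaller than every power of $\e$.

\begin{theorem}\label{main}
There is a deterministic mapping $(A,u_0)\mapsto ZD[A,u_0]$, defined for all $A\in X^3$, with the following properties for every $t\in\R$.
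\begin{enumerate}
\item $ZD[A,u_0](t)$ is a nonnegative function with integral $\|A\|_{L^2}^2$.
\item Under assumption \eqref{data},
$$\sup_{x\in\R}\Big|\int_x^\infty\big(|\psi^\e(t,y)|^2-ZD[A,u_0](t,y)\big)\,dy\Big|\longrightarrow0$$
in probability as $\e\to0$. The convergence is almost sure along every sequence $\e_j\to0$ such that $\sum_j\e_j|\log(\e_j\sigma_{\e_j})|<\infty$.
\item If $A_j\to A$ in $L^1\cap L^2$ and $u_{0,j}\to u_0$ almost everywhere, then $ZD[A_j,u_{0,j}](t)$ converges to $ZD[A,u_0](t)$ weakly in the sense of measures.
\end{enumerate}
\end{theorem}

Thus the limit is well posed in a rough topology, although \eqref{Euler} is ill posed in every Sobolev space. To describe it, we introduce the region under the graph of $|A|$, together with a measure and a map to the upper half plane $\C_+$,
\begin{gather*}
D:=\{z=(y,\eta):0<\eta<|A(y)|\}\ ,\\
d\nu(z):=\frac{2\eta\,d\eta\,dy}{\sqrt{|A(y)|^2-\eta^2}}\ ,\qquad \zeta(z):=-\frac{u_0(y)}2+i\eta\ .
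\end{gather*}
Let $G(\lambda,\mu):=\frac1{2\pi}\log\big|\frac{\lambda-\overline\mu}{\lambda-\mu}\big|$ be the Green function of $\C_+$. For measurable $f:D\to[0,1]$, set
\begin{equation}\label{F}
\begin{split}
F_{t,x}(f):={}&\int_D\eta\,\big(y+tu_0(y)-x\big)f(z)\,d\nu(z)\\
&+\iint_{y<y'}G\big(\zeta(z),\zeta(z')\big)\,f(z)\big(1-f(z')\big)\,d\nu(z)\,d\nu(z')\ .
\end{split}
\end{equation}

\begin{theorem}\label{formula}
The functional $F_{t,x}$ is concave and attains its maximum. The limit in Theorem \ref{main} is
\begin{equation}\label{ZD}
ZD[A,u_0]=\partial_x^2Q\ ,\qquad Q(t,x):=\frac2\pi\max_{0\le f\le1}F_{t,x}(f)\ .
\end{equation}
Moreover, the momentum density $\e\im(\overline{\psi^\e}\partial_x\psi^\e)$ converges in probability to $-\partial_t\partial_xQ$ in the sense of distributions on $\R^2$.
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item The first term of \eqref{F} alone would give free transport along the lines $y+tu_0(y)$. This is the analogue of the formula of \cite{G23}, where solitons do not shift each other. One may think of $z$ as the label of a soliton, and of $f(z)$ as the proportion of such solitons lying to the right of $x$ at time $t$. The second term then adds up the position shifts \cite{ZS72} of the pairs which have exchanged their order.
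\item Formula \eqref{ZD} is of Lax--Levermore type. Formal differentiation of its optimality condition in $x$ and $t$ gives the dispersion relations of El and Tovbis \cite{ET20}, which Kuijlaars and Tovbis \cite{KT21} related to Green energies. Integrated forms of such kinetic equations also appear in generalized hydrodynamics \cite{HD24}. We do not use these connections.
\item Some genericity is necessary: analytic data without noise have a different limit, see section \ref{special}. Our results say nothing about one prescribed datum without noise, and they do not describe the oscillations at scale $\e$.
\end{enumerate}

Free transport produces infinite densities at caustics, and the nonlinearity is focusing. Nevertheless the limit obeys a maximum principle.

\begin{corollary}\label{maxprinciple}
For every $t\in\R$,
$$0\le ZD[A,u_0](t)\le\sup_{y\in\R}\Big(2|A(y)|^2+\frac12u_0(y)^2\Big)\ .$$
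\end{corollary}

The next consequence is that the focusing pressure in \eqref{Euler} disappears.

\begin{corollary}\label{frozen}
If $u_0$ is nondecreasing and $t\ge0$, then $ZD[A,u_0](t)$ is the image of the measure $|A(y)|^2dy$ under $y\mapsto y+tu_0(y)$. For data with no phase,
$$ZD[A,0](t,x)=|A(x)|^2\qquad\text{for all }t\in\R\ .$$
\end{corollary}

Finally, here is a deterministic consequence for smooth data.

\begin{corollary}\label{baire}
Fix $S$. For every $A$ in a dense $G_\delta$ subset of $\mathcal S(\R)$, there is a sequence $\e\to0$ along which the solution of \eqref{NLS} with $A^\e=A$ satisfies $|\psi^\e|^2\to ZD[A,u_0]$ in $\mathcal D'(\R^2)$.
\end{corollary}

\subsection{Structure of the paper}
In section \ref{var} we characterize the maximizers of \eqref{F} by a subharmonicity property, and we prove the bound of Corollary \ref{maxprinciple}. This property will come from the holomorphy of the transfer matrix between two points of space--time, provided the angle between the two Jost solutions is not exponentially small. Section \ref{initial} proves this angle bound at $t=0$. Section \ref{darboux}, which is the core of the paper, proves it at every time. Theorems \ref{main} and \ref{formula} and Corollary \ref{baire} follow in section \ref{proofs}. Section \ref{special} contains the proof of Corollary \ref{frozen} and the comparison with analytic data.

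We use standard facts on subharmonic functions \cite[Chapter III]{Ho94}. In particular, a sequence of nonpositive subharmonic functions on $\C_+$ either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function.

\section{The variational problem and the maximum principle}\label{var}

In this section $A\in X^3$ is fixed. For $\lambda\in\C_+$ we write $\eta=\im\lambda$ and
$$\theta=\theta(t,x,\lambda):=\lambda x+\lambda^2t\ ,\qquad k(y,\lambda):=\Big|\im\sqrt{(\lambda+u_0(y)/2)^2+|A(y)|^2}\Big|\ .$$
The function $k(y,\cdot)-\eta$ is continuous, vanishes on $\R$ and at infinity, and is harmonic off the segment $-u_0(y)/2+i[0,|A(y)|]$. On this segment $k=0$, and the jump of its normal derivative is $2\eta(|A(y)|^2-\eta^2)^{-1/2}$. Therefore
\begin{equation}\label{thouless}
0\le\eta-k(y,\lambda)=\int_0^{|A(y)|}G\big(\lambda,\zeta(y,\eta')\big)\frac{2\eta'\,d\eta'}{\sqrt{|A(y)|^2-\eta'^2}}\le|A(y)|\ ,
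\end{equation}
the last inequality coming from the maximum principle. We set
$$\alpha(\lambda):=\int_\R(k(y,\lambda)-\eta)\,dy\ ,\qquad V_y(\lambda):=-\eta y+\int_y^\infty(k(y',\lambda)-\eta)\,dy'\ .$$
The function $\alpha$ is continuous, $-\|A\|_{L^1}\le\alpha\le0$, and $\alpha$ tends to $0$ on $\R$ and at infinity. For each $\lambda$, the function $y\mapsto V_y(\lambda)$ has derivative $-k\le0$ and maps $\R$ onto $\R$.

For $f:D\to[0,1]$ and for a subharmonic function $v$, define
$$v_f(\lambda):=-\int_DG(\lambda,\zeta(z))f(z)\,d\nu(z)\ ,\qquad \mathcal M(v):=\frac2\pi\int_{\C_+}\eta\,\Delta v\ .$$
By \eqref{thouless}, $v_f+v_{1-f}=\alpha$. Both terms are subharmonic, hence upper semicontinuous, so both are continuous. Also $\alpha\le v_f\le0$ and
$$\mathcal M(v_f)=\frac2\pi\int_D\eta f\,d\nu\ ,\qquad \mathcal M(v_f)+\mathcal M(v_{1-f})=\|A\|_{L^2}^2\ .$$

We call a continuous function $V$ on $\C_+$ \emph{admissible} if $|V-V_y|$ is subharmonic for every rational $y$. Equivalently, $V-V_y$ is subharmonic where it is positive and superharmonic where it is negative.

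\begin{lemma}\label{comparison}
If $V$ and $V'$ are admissible and $V-V'\le|\alpha|$, then $V\le V'$.
\end{lemma}
\begin{proof}
Suppose $V(\lambda)>V'(\lambda)$. There is a rational $y$ with $V(\lambda)>V_y(\lambda)>V'(\lambda)$. Near $\lambda$, both $V-V_y$ and $V_y-V'$ are subharmonic, and so is their sum. Hence $(V-V')_+$ is subharmonic in $\C_+$. It tends to $0$ on $\R$ and at infinity, so it vanishes.
\end{proof}

\begin{lemma}\label{maximizer}
The functional $F_{t,x}$ is concave and has a maximizer $f$. The potential $v_f$ is the only function $v$ such that $\alpha\le v\le0$ and $v-\im\theta$ is admissible.
\end{lemma}
\begin{proof}
Since $\nu(D)=2\|A\|_{L^1}$, we have
\begin{equation}\label{energy}
\iint G(\zeta(z),\zeta(z'))\,d\nu\,d\nu=\int_D|\alpha(\zeta)|\,d\nu\le2\|A\|_{L^1}^2\ .
\end{equation}
So the kernel is integrable, $F_{t,x}$ is weak-$*$ continuous on $\{0\le f\le1\}\subset L^\infty(\nu)$, and a maximizer exists. The quadratic part of $F_{t,x}$ is $-\frac12\iint Gff\,d\nu\,d\nu$, which is concave because Green energies are nonnegative.

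Set $V:=v_f-\im\theta$. As $\im\theta(t,x,\zeta(z))=\eta(x-tu_0(y))$, the gradient of $F_{t,x}$ at $f$, evaluated at $z=(y,\eta)$, is
\begin{equation}\label{gradient}
\eta(y+tu_0(y)-x)+\int_{y'>y}G(\zeta,\zeta(z'))\,d\nu(z')+v_f(\zeta)=(V-V_y)(\zeta(z))\ .
\end{equation}
For a maximizer, $f=1$ almost everywhere on the set where \eqref{gradient} is positive, and $f=0$ almost everywhere on the set where it is negative.

Fix $y_0$. The measure $\Delta(V-V_{y_0})$ is the image of $(f-{\bf 1}_{y>y_0})\nu$ under $\zeta$. If $\zeta(z)\in\{V>V_{y_0}\}$ and $y>y_0$, then $V>V_y$ at $\zeta(z)$, so $f(z)=1$. Hence $\Delta(V-V_{y_0})\ge0$ on $\{V>V_{y_0}\}$. In the same way it is nonpositive on $\{V<V_{y_0}\}$. Thus $V$ is admissible. Uniqueness follows from Lemma \ref{comparison}.
\end{proof}

We write $v_{t,x}$ for this potential and set $M(t,x):=\mathcal M(v_{t,x})$. Using a maximizer at $x$ as a competitor at $x'$ gives
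$$Q(t,x')\ge Q(t,x)-(x'-x)M(t,x)\ .$$
So $-M(t,x)$ is a subgradient of the convex function $Q(t,\cdot)$. We claim that, for $x<x'$,
\begin{equation}\label{lip}
0\le M(t,x)-M(t,x')\le2r^2(x'-x)\ ,\qquad r^2:=\sup_\R\big(|A|^2+u_0^2/4\big)\ .
\end{equation}
The first inequality is convexity. By Lemma \ref{comparison},
$$w:=v_{t,x}-v_{t,x'}\ge-\eta(x'-x)\ .$$
The function $w$ is harmonic for $|\lambda|>r$ and vanishes on $\R$ and at infinity. Therefore $w\ge-(x'-x)r^2\eta/|\lambda|^2$ for $|\lambda|\ge r$. Since
\begin{equation}\label{Gasym}
2R\,G(iR,\lambda)\to\frac2\pi\im\lambda\qquad\text{as }R\to+\infty
\end{equation}
uniformly for bounded $\lambda$, we have $-2R\,w(iR)\to M(t,x)-M(t,x')$. This proves \eqref{lip}.

We now take \eqref{ZD} as the definition of $ZD[A,u_0]$. By \eqref{lip}, $\partial_xQ=-M$ and Corollary \ref{maxprinciple} holds. Moreover \eqref{energy} gives
\begin{equation}\label{free}
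0\le Q(t,x)-\int_\R(y+tu_0(y)-x)_+|A(y)|^2dy\le\frac2\pi\|A\|_{L^1}^2\ .
\end{equation}
Hence $M(t,-\infty)=\|A\|_{L^2}^2$ and $M(t,+\infty)=0$. This is property (1) of Theorem \ref{main}, and $M(t,x)=\int_x^\infty ZD[A,u_0](t,y)\,dy$.

All our convergence statements will be deduced from the following criterion.

\begin{lemma}\label{criterion}
Fix $(t,x)$. Let $v_\pm^j\le0$ be subharmonic in $\C_+$, and let $M_\pm^j\ge\mathcal M(v_\pm^j)$. Assume that, as $j\to\infty$,
\begin{enumerate}
\item $v_+^j+v_-^j\to\alpha$ in $L^1_{\rm loc}$ and $M^j_++M^j_-\to\|A\|_{L^2}^2$;
\item for every rational $y$, there are subharmonic functions $w^j$ such that $w^j-|v_+^j-\im\theta-V_y|\to0$ in $L^1_{\rm loc}$.
\end{enumerate}
Then $M^j_+\to M(t,x)$.
\end{lemma}
\begin{proof}
The sequences $v^j_\pm$ are relatively compact in $L^1_{\rm loc}$. Let $v_\pm$ be subharmonic limits along a subsequence. The subharmonic functions $v_++v_-$ and $\alpha$ agree almost everywhere, hence everywhere. So $v_+$ is continuous and $\alpha\le v_+\le0$. By (2), $v_+-\im\theta$ is admissible, and Lemma \ref{maximizer} gives $v_+=v_{t,x}$. Thus the whole sequences converge. The positive measures $\Delta v^j_\pm$ converge vaguely, so
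$$\liminf M_+^j\ge M(t,x)\ ,\qquad \liminf M_-^j\ge\|A\|_{L^2}^2-M(t,x)\ .$$
We conclude by the second part of (1).
\end{proof}

\section{The Jost solutions at the initial time}\label{initial}

\subsection{Notation}
We often omit the index $\e$. For an amplitude in $X^3$, the solution $\psi$ is continuous in time with values in $H^3\cap X^{0,1}$ \cite{Ca03}. It is therefore a classical solution, and $\psi(t)\in L^1$. Equation \eqref{NLS} is the compatibility condition \cite{ZS72} of
\begin{equation}\label{lax}
\e\partial_x\phi=U\phi\ ,\qquad \e\partial_t\phi=W\phi\ ,
\end{equation}
where
$$U=\begin{pmatrix}-i\lambda&\psi\\-\overline\psi&i\lambda\end{pmatrix},\qquad W=\lambda U+\frac i2\begin{pmatrix}|\psi|^2&\e\partial_x\psi\\ \e\partial_x\overline\psi&-|\psi|^2\end{pmatrix}.$$
The transfer matrix of \eqref{lax} between two points of $\R^2$ is entire in $\lambda$ and has determinant $1$. Every solution satisfies
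\begin{equation}\label{norms}
\begin{split}
\e\partial_x|\phi|^2&=2\eta(|\phi_1|^2-|\phi_2|^2)\ ,\\
\e\partial_x(|\phi_1|^2-|\phi_2|^2)&=2\eta|\phi|^2+4\re(\psi\overline{\phi_1}\phi_2)\ .
\end{split}
\end{equation}

Let $(e_1,e_2)$ be the canonical basis of $\C^2$. For $\lambda\in\C_+$, the Jost solutions of \eqref{lax} are
$$\phi^\pm=e^{\pm i\theta/\e}n^\pm\ ,\qquad n^-(t,-\infty)=e_1\ ,\quad n^+(t,+\infty)=e_2\ .$$
This normalization is preserved by the second equation in \eqref{lax}, because $W\to\diag(-i\lambda^2,i\lambda^2)$ as $|x|\to\infty$. We recall the standard consequences of the Volterra equations for $n^\pm$, see for instance \cite[Chapter 2]{APT04}. The functions $n^\pm$ are holomorphic in $\lambda$. The Wronskian $a(\lambda):=\det(\phi^-,\phi^+)$ does not depend on $(t,x)$, and $n^-(t,+\infty)=ae_1$, $n^+(t,-\infty)=ae_2$. If $\int_x^\infty|\psi|\le\e/4$, then $|n^+(x)-e_2|\le1/2$. Finally, as $R\to+\infty$,
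\begin{equation}\label{large}
|n^+(t,x,iR)|=1-\frac1{2\e R}\int_x^\infty|\psi(t,y)|^2dy+o(1/R)\ .
\end{equation}
Symmetric statements hold for $n^-$.

We introduce the subharmonic functions of $\lambda$
$$v_\pm^\e(t,x,\lambda):=\e\log|n^\pm(t,x,\lambda)|\ ,\qquad \alpha^\e(\lambda):=\e\log|a(\lambda)|\ .$$
By \eqref{norms},
\begin{equation}\label{monotone}
0\le\pm\partial_xv^\e_\pm\le2\eta\ ,\qquad\text{hence}\qquad v^\e_\pm\le0\ .
\end{equation}
By the Riesz decomposition, $-v_\pm^\e$ dominates the Green potential of $\Delta v^\e_\pm$. Fatou's lemma, \eqref{Gasym} and \eqref{large} then give
\begin{equation}\label{mass}
\mathcal M(v_+^\e)\le\int_x^\infty|\psi(t,y)|^2dy\ ,\qquad \mathcal M(v_-^\e)\le\int_{-\infty}^x|\psi(t,y)|^2dy\ .
\end{equation}
When $a(\lambda)\neq0$, let $P_\lambda(t,x)$ be the projection of $\C^2$ onto $\phi^+$ along $\phi^-$. Its norm is $|\phi^+||\phi^-|/|a|$. The central quantity of this paper is the \emph{defect}
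\begin{equation}\label{defect}
d^\e(t,x,\lambda):=\e\log\|P_\lambda(t,x)\|=v_+^\e+v_-^\e-\alpha^\e\ \ge0\ .
\end{equation}
Note that $\alpha^\e\le v^\e_\pm\le0$.

\subsection{The effect of the noise}
In the rest of this section $t=0$, and $T(x,y)$ is the transfer matrix from $y$ to $x$. We set
$$\tau:=\e\sigma_\e\ ,\qquad L:=\e^{-2}\ ,$$
so that $\tau\le\e$ and $\e\log\tau\to0$. All estimates are for $\e$ small, uniformly for $\lambda$ in a given compact subset of $\C_+$.

Given $N$, let $\Omega(\lambda)$ be the set of $\xi\in X^s$ such that $\|A^\e\|_{X^s}\le1/\e$ and, whenever $-L\le y\le x\le L$,
\begin{equation}\label{good}
|a|\ge\tau^N|\phi^+(x)||\phi^-(x)|\ ,\qquad |\phi^-(x)|\ge\tau^N\|T(x,y)\|\,|\phi^-(y)|\ .
\end{equation}
The next lemma is in the spirit of Hager's results on random perturbations of nonselfadjoint operators \cite{Ha06}.

\begin{lemma}\label{anticonc}
For every $n$ there is $N$ such that $\P(\xi\notin\Omega(\lambda))\le\e^n$.
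\end{lemma}
\begin{proof}
By Fernique's theorem, the event $\Omega_0:=\{\|A^\e\|_{X^s}\le1/\e\}$ fails with probability at most $e^{-c/\e^2}$. Divide $[-L,L]$ into $O(\e^{-5})$ equal intervals of length between $\e^3/2$ and $\e^3$. On $\Omega_0$, transfer matrices within one interval are $I+O(\e)$.

Let $J=[y,y']$ be one of the intervals. Let $u,w$ be unit vectors of $\C^2$ which depend measurably on the restriction of $\psi$ to $\R\setminus J$, and let $\ell:=\det(T(y',y)u,w)$. We claim that, for $0<\kappa\le\e$,
\begin{equation}\label{small}
\P\big(\Omega_0\cap\{|\ell|\le\kappa\}\big)\le\kappa\,\e^{-C}\sigma_\e^{-1}\ .
\end{equation}
For $\omega\in\{1,i\}$ put $c_\omega:=\omega u_2w_2+\overline\omega u_1w_1$. On the event in \eqref{small}, $w$ is a unimodular multiple of $u$ up to $O(\e)$. Hence
$$|c_1|^2+|c_i|^2=2(|u_1|^4+|u_2|^4)+O(\e)\ge1-O(\e)\ ,$$
and $|c_\omega|\ge1/2$ for at least one $\omega$. We estimate the corresponding event for each $\omega$.

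Take $h\in C_0^\infty(J)$ with $h\ge0$, $\int h=1$ and $m:=\|he^{-iS/\e}\|_{X^{s+1}}\le\e^{-C}$. Write $\xi=\xi'+g\,\omega he^{-iS/\e}/m$, where $g$ is a standard real Gaussian variable independent of $\xi'$. The vectors $u,w$ depend only on $\xi'$. Given $\xi'$, the values of $g$ for which $\Omega_0$ holds form an interval. On this interval, Duhamel's formula gives
$$\frac{d\ell}{dg}=\frac{\sigma_\e}{\e m}\big(c_\omega+O(\e)\big)\ .$$
If $|c_\omega|\ge1/2$, the function $\re(\overline{c_\omega}\,\ell)$ has derivative at least $\sigma_\e/(8\e m)$. This proves \eqref{small}.

We use \eqref{small} with $\kappa=2\tau^N$, $u=\phi^-(y)/|\phi^-(y)|$, and two choices of $w$. For $w=\phi^+(y')/|\phi^+(y')|$ we have $|a|=|\ell|\,|\phi^-(y)||\phi^+(y')|$. Next let $x\ge y'$ be a point of the subdivision, and choose $w$ with $|T(x,y')w|=\|T(x,y')\|^{-1}$. Since $T(x,y')$ preserves determinants,
$$|\ell|\,|\phi^-(y)|\le|\phi^-(x)|\,\|T(x,y')\|^{-1}\ .$$
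There are $O(\e^{-10})$ choices in all. If $|\ell|>\kappa$ for each of them, \eqref{good} holds, because moving a point within an interval costs a factor $1+O(\e)$. It remains to take $N$ large.
\end{proof}

On $\Omega(\lambda)$, the Jost solutions grow at the rate given by frozen coefficients.

\begin{lemma}\label{time0}
Fix $\xi$, $\lambda$, $N$, and a sequence $\e\to0$ along which $\xi\in\Omega(\lambda)$. Then, for every $y\in\R$,
$$d^\e(0,y,\lambda)\to0\ ,\qquad \alpha^\e(\lambda)\to\alpha(\lambda)\ ,\qquad v^\e_+(0,y,\lambda)-\eta y\to V_y(\lambda)\ .$$
\end{lemma}
\begin{proof}
The first limit follows from \eqref{good}. We next show that, for $y<x$,
\begin{equation}\label{growth}
\e\log\frac{|\phi^-(x)|}{|\phi^-(y)|}\to\int_y^xk(y',\lambda)\,dy'\ .
\end{equation}
The unitary change of unknown $\phi=\diag(e^{iS/2\e},e^{-iS/2\e})w$ gives
$$\e\partial_xw=\begin{pmatrix}-i(\lambda+u_0/2)&A^\e\\-\overline{A^\e}&i(\lambda+u_0/2)\end{pmatrix}w\ .$$
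This matrix converges uniformly to a continuous matrix whose eigenvalues have real parts $\pm k$. Fix $x_0$ and $\beta>0$, and put $k_0:=k(x_0,\lambda)$. In a suitable constant basis, for $x$ near $x_0$ and $\e$ small, the matrix is within $\beta$ of $\diag(\mu,-\mu)$, where $\re\mu=k_0$. So solutions grow at rate at most $(k_0+\beta)/\e$. If $k_0>2\beta$, the cone $|w_2|\le|w_1|$ is invariant, and in this cone $|w_1|$ grows at rate at least $(k_0-2\beta)/\e$. If $k_0\le2\beta$ we simply use $\|T\|\ge1$. In both cases, for $y<x$ near $x_0$,
$$\big|\e\log\|T(x,y)\|-k_0(x-y)\big|\le2\beta(x-y)+O(\e)\ .$$
By \eqref{good}, the left side of \eqref{growth} equals $\e\log\|T(x,y)\|+o(1)$, and it is additive over adjacent intervals. A finite covering, followed by $\beta\to0$, proves \eqref{growth}.

Now take $R$ so large that $|A^\e|\le\eta$ outside $[-R,R]$. By \eqref{norms}, $|n_2^-|\le|n_1^-|$ on $]-\infty,-R]$. As $\e\partial_xn_1^-=\psi n_2^-$, we get $|v_-^\e(0,-R)|\le\int_{-\infty}^{-R}|A^\e|$. Likewise $|v_+^\e(0,R)|\le\int_R^\infty|A^\e|$. Letting $R\to\infty$, we deduce from \eqref{growth} that $v_-^\e(0,y)\to\int_{-\infty}^y(k-\eta)$. Identity \eqref{defect} at the point $R$ then gives $\alpha^\e\to\alpha$. The same identity at the point $y$ gives the last limit.
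\end{proof}

\section{A Darboux transformation and the vanishing of the defect}\label{darboux}

The goal of this section is the following estimate, in which $d\lambda$ is the area measure.

\begin{proposition}\label{key}
For every $(t,x)\in\R^2$ and every compact set $K\subset\C_+$, there is $C$ such that, for $\e$ small,
$$\E\int_K\min\big(1,d^\e(t,x,\lambda)\big)\,d\lambda\le C\e|\log\tau|\ .$$
\end{proposition}

We know nothing about the law of $\psi(t)$, so the argument of Lemma \ref{anticonc} is not available. We use instead a transformation which maps solutions to solutions. At time $0$ it hardly changes the law of the datum. At time $t$ it increases the quantity
$$Z(\psi):=\int_x^\infty(y-x)|\psi(t,y)|^2\,dy$$
by at least $2\e d^\e$, up to small errors. Since the mean of $Z$ hardly changes, the defect has to be small.

\subsection{The transformation}
We recall the classical Darboux transformation \cite{MS91}. Let $\psi$ be a classical solution of the equation in \eqref{NLS}, let $\phi\ne0$ solve \eqref{lax} at $\lambda\in\C_+$, and let $\Pi$ be the orthogonal projection onto $\phi$. Then $\psi+4\eta\Pi_{12}$ is again a solution. For every $\mu$, the matrix $(\mu-\overline\lambda)I-2i\eta\Pi$ maps solutions of \eqref{lax} at $\mu$ for the old potential to solutions at $\mu$ for the new one. From \eqref{norms} we also get
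\begin{equation}\label{onefold}
|\psi+4\eta\Pi_{12}|^2=|\psi|^2+\e^2\partial_x^2\log|\phi|^2\ .
\end{equation}

Let $\delta>0$ be small, and set
$$\lambda':=\lambda+\delta\ ,\qquad \chi:=\frac{\delta}{\delta+2i\eta}\ ,\qquad\text{so that}\quad\re\chi=|\chi|^2\ .$$
We perform a first transformation at $\lambda$, with $\phi=\phi^+(\lambda)$. We then perform a second one at $\lambda'$, with
$$\phi':=\big(\delta\,\Pi+(\delta+2i\eta)(I-\Pi)\big)\phi^-(\lambda')\ne0\ .$$
If $\Pi'$ is the orthogonal projection onto $\phi'$, the resulting solution is
\begin{equation}\label{tilde}
\tilde\psi=\psi+4\eta(\Pi+\Pi')_{12}\ .
\end{equation}

\begin{lemma}\label{increase}
Assume that $a(\lambda')\ne0$ and $\tilde\psi(0)\in X^3$. Then $\tilde\psi$ is the solution of the Cauchy problem with datum $\tilde\psi(0)$, and
$$\frac{Z(\tilde\psi)-Z(\psi)}{2\e}\ge d^\e(t,x,\lambda')+v_+^\e(t,x,\lambda)-v^\e_+(t,x,\lambda')+\e\log|\chi|\ .$$
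\end{lemma}
\begin{proof}
The difference $\tilde\psi-\psi$ is bounded. Since $|\e\partial_x\log|\phi|^2|\le2\eta$, formula \eqref{onefold} shows that each step increases the squared $L^2$ norm by at most $4\e\eta$. Thus $\tilde\psi$ is locally bounded in time with values in $L^2\cap L^\infty$. Uniqueness holds in this class, by Duhamel's formula and Gronwall's lemma.

Applying \eqref{onefold} twice, we get $|\tilde\psi|^2-|\psi|^2=\e^2\partial_x^2\log(|\phi^+(\lambda)|^2|\phi'|^2)$. Up to a factor independent of $x$, the argument of the logarithm is
$$\Gamma:=4\eta^2\big|\det(n^-(\lambda'),n^+(\lambda))\big|^2+\delta^2|n^-(\lambda')|^2|n^+(\lambda)|^2\ .$$
It tends to $(4\eta^2+\delta^2)|a(\lambda')|^2$ at $+\infty$. Both $\psi(t)$ and $\tilde\psi(t)$ belong to $X^{0,1}$, so we may integrate twice:
$$Z(\tilde\psi)-Z(\psi)=\e^2\log\frac{\Gamma(t,x)}{\Gamma(t,+\infty)}\ge2\e^2\log\frac{|\chi|\,|n^-(t,x,\lambda')|\,|n^+(t,x,\lambda)|}{|a(\lambda')|}\ .$$
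In view of \eqref{defect}, this is the claim.
\end{proof}

\subsection{Approximate invariance of the Gaussian measure}
We need a simple quantitative form of Ramer's theorem \cite{Ra74}.

\begin{lemma}\label{ramer}
Let $\Phi:X^s\to X^{s+1}$ be bounded by $\beta$ and Lipschitz with constant $\beta$. Then the total variation distance between the laws of $\xi+\Phi(\xi)$ and $\xi$ is at most $C\beta$.
\end{lemma}
\begin{proof}
We may assume that $\beta$ is small. Let $\pi_m$ be the orthogonal projection of $X^{s+1}$ onto the real span of $h_1,\dots,h_m$. Given $(g_j)_{j>m}$, the map $\xi\mapsto\xi+\pi_m\Phi(\xi)$ acts on $g=(g_1,\dots,g_m)$ as $g\mapsto g+B(g)$. Here $B$ is Lipschitz, $|B|\le\beta$, and almost everywhere
$$\|DB\|_{HS}^2\le\beta^2\sum_j\|h_j\|_{X^s}^2\le C\beta^2\le\frac14\ .$$
So this map is bi-Lipschitz on $\R^m$. The relative entropy of the law of $g+B(g)$ with respect to that of $g$ is
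$$\E\Big[\frac12|B|^2+g\cdot B-\log\det(I+DB)\Big]\ .$$
Gaussian integration by parts replaces $g\cdot B$ by $\tr DB$, so this entropy is at most $C\beta^2$, uniformly in $m$. Pinsker's inequality proves the lemma for $\pi_m\Phi$. We let $m\to\infty$, using the lower semicontinuity of total variation under convergence in law.
\end{proof}

Fix $N$, let $\Omega:=\Omega(\lambda)\cap\Omega(\lambda')$, and write $\tilde\psi(0)=\tilde Ae^{iS/\e}$.

\begin{lemma}\label{invariance}
There is $C$, which depends on $N$ but not on $\delta$, such that the following holds if $\delta\le\tau^C$. There is a continuous map $\mathcal T:X^s\to X^s$ such that the laws of $\mathcal T(\xi)$ and $\xi$ are at total variation distance at most $\delta\tau^{-C}$, and, for $\xi\in\Omega$,
$$\tilde A=A_0+\sigma_\e\mathcal T(\xi)\ ,\qquad \|\tilde A-A^\e\|_{X^s}\le\delta\tau^{-C}\ .$$
\end{lemma}
\begin{proof}
Everything takes place at $t=0$. We call a map from $\Omega\subset X^s$ to a Banach space \emph{tame} if its supremum and its Lipschitz constant are at most $\tau^{-C}$, with $C$ independent of $\e$ and $\delta$. Multiplication by $e^{\pm iS/\e}$ has norm $O(\e^{-r})$ on $X^{r,m}$, so $\psi$ is tame in $X^s$.

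\smallskip\noindent\emph{Step 1: $P_\lambda$ is tame in $L^\infty$.}
The Green kernel of $\partial_x-\e^{-1}U$ is
$$\mathcal G(x,y)=T(x,y)P_\lambda(y)\ \text{ if }x>y\ ,\qquad \mathcal G(x,y)=T(x,y)(P_\lambda(y)-I)\ \text{ if }x<y\ .$$
For $y<x$, both $\mathcal G(x,y)$ and $\mathcal G(y,x)$ have norm $|\phi^+(x)||\phi^-(y)|/|a|$. By \eqref{good}, this is at most $\tau^{-2N}$ if $x,y\in[-L,L]$. In general, let $\hat x$ be the point of $[-L,L]$ closest to $x$. On $\Omega$ we have $\int_{|x|>L}|\psi|\le\e/4$. Together with \eqref{monotone}, this gives $|n^\pm(x)|\le2|n^\pm(\hat x)|$. Consequently
$$\|\mathcal G(x,y)\|\le4\tau^{-2N}\exp\big(-\eta(|x-y|-2L)_+/\e\big)\ .$$
For two matrices $U_1,U_2$ whose kernels obey this bound, the resolvent identity
$$\mathcal G_2(x,y)-\mathcal G_1(x,y)=\e^{-1}\int_\R\mathcal G_1(x,y')(U_2-U_1)(y')\,\mathcal G_2(y',y)\,dy'$$
shows that the two projections differ by at most $\tau^{-C}\|U_2-U_1\|_{L^\infty}$. Hence $P_\lambda$ and $P_{\lambda'}$ are tame in $L^\infty$, and
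\begin{equation}\label{close}
\|P_\lambda-P_{\lambda'}\|_{L^\infty}\le\delta\tau^{-C}\ .
\end{equation}

\smallskip\noindent\emph{Step 2: the nonlinear part of $P_\lambda$ is tame in $X^{s+1}$.}
Write
$$P_\lambda=\begin{pmatrix}\gamma&p\\ \overline q&1-\gamma\end{pmatrix},\qquad \mathcal R_\mu:=(\e\partial_x+2i\mu)^{-1}\ .$$
The functions $\gamma,p,q$ tend to $0$ at $\pm\infty$. For $\mu\in\{\lambda,\overline\lambda,\lambda',\overline{\lambda'}\}$, the operator $\mathcal R_\mu$ is the convolution with an exponentially decaying kernel. It maps $X^{r,m}$ to $X^{r+1,m}$ with norm $O(1/\e)$. The equation $\e\partial_xP_\lambda=[U,P_\lambda]$ reads
$$p=\mathcal R_\lambda(\psi-2\gamma\psi)\ ,\qquad q=\mathcal R_{\overline\lambda}(\psi-2\overline\gamma\psi)\ ,\qquad \e\partial_x\gamma=\psi\overline q+\overline\psi p\ .$$
By Step 1, $p$ and $q$ are tame in $X^{1,s}$. Suppose they are tame in $X^{r,s}$, with $1\le r\le s$. Then $\partial_x\gamma$ is tame in $X^{r,2s}$. Integrating from $\pm\infty$ and using $s\ge3$, we find that $\gamma$ is tame in $X^{r+1,s+1}$. Hence $p-\mathcal R_\lambda\psi$ and $q-\mathcal R_{\overline\lambda}\psi$ are tame in $X^{r+1,s+1}$, and $p,q$ are tame in $X^{r+1,s}$.

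Let $\equiv$ denote equality modulo a map which is tame in $X^{s+1}$. By induction, $p,q$ are tame in $X^{s+1,s}$ and
\begin{equation}\label{equiv}
\gamma\equiv0\ ,\qquad p\equiv\mathcal R_\lambda\psi\ ,\qquad q\equiv\mathcal R_{\overline\lambda}\psi\ .
\end{equation}
The same holds at $\lambda'$. We record two consequences of the Leibniz rule. The product of two maps which are tame in $X^{s+1,s}$ is $\equiv0$. If $h\equiv1$ and $|h|\ge1/2$, then $1/h\equiv1$.

\smallskip\noindent\emph{Step 3: the structure of $\tilde\psi$.}
By \eqref{close}, $|\tr(P_\lambda P_{\lambda'})-1|\le1/2$ if $\delta\le\tau^C$ with $C$ large. Then
$$Y:=\frac{P_\lambda P_{\lambda'}}{\tr(P_\lambda P_{\lambda'})}$$
is the projection onto $\phi^+(\lambda)$ along $\phi^-(\lambda')$. Take an orthonormal basis whose first vector is parallel to $\phi^+(\lambda)$. In this basis $\phi^-(\lambda')$ is parallel to $(c,1)$ for some $c\in\C$, and $\phi'$ is parallel to $(\chi c,1)$. Thus
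$$Y=\begin{pmatrix}1&-c\\0&0\end{pmatrix},\qquad \Pi+\Pi'=\frac1{1+|\chi c|^2}\begin{pmatrix}1+2|\chi c|^2&\chi c\\ \overline{\chi c}&1\end{pmatrix}.$$
Using $\re\chi=|\chi|^2$, we obtain the identity, independent of the basis,
\begin{equation}\label{sum}
\Pi+\Pi'=\frac{I+2|\chi|^2YY^*-\chi Y-\overline\chi Y^*}{1+|\chi|^2(\tr YY^*-1)}\ .
\end{equation}
In the canonical basis, \eqref{equiv} gives
$$Y\equiv\begin{pmatrix}0&\mathcal R_\lambda\psi\\ \overline{\mathcal R_{\overline{\lambda'}}\psi}&1\end{pmatrix},\qquad (YY^*)_{12}\equiv\mathcal R_\lambda\psi\ ,\qquad \tr YY^*\equiv1\ .$$
We insert this into \eqref{sum} and \eqref{tilde}. Since $2|\chi|^2-\chi=\overline\chi$ and $\chi=O(\delta)$,
\begin{equation}\label{structure}
\delta^{-1}(\tilde\psi-b\psi)\equiv0\ ,\qquad b:=I+4\eta\overline\chi\,(\mathcal R_\lambda-\mathcal R_{\overline{\lambda'}})\ .
\end{equation}
In particular $\|\tilde A-A^\e\|_{X^s}\le\delta\tau^{-C}$. The operator $b$ multiplies $e^{i\kappa x/\e}$, $\kappa\in\R$, by
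$$1-\frac{8i\eta\delta}{(\kappa+2\lambda)(\kappa+2\overline{\lambda'})}=\frac{(\kappa+2\overline\lambda)(\kappa+2\lambda')}{(\kappa+2\lambda)(\kappa+2\overline{\lambda'})}\ .$$
So $b$ is unitary on $L^2$, and so is $b_S:=e^{-iS/\e}\,b\,e^{iS/\e}$.

\smallskip\noindent\emph{Step 4: the linear part.}
The operator $\Lambda:=(1+\partial_x)^{s+1}\la x\ra^{s+1}$ is unitary from $X^{s+1}$ onto $L^2$. Hence $\mathcal U:=\Lambda^{-1}b_S\Lambda$ is unitary on $X^{s+1}$, and $\|\mathcal U-I\|\le C\delta$ on this space. Let
$$\mathcal L:=\e\partial_x+iu_0+2i\mu\ ,\qquad \mathcal L^{-1}=e^{-iS/\e}\mathcal R_\mu e^{iS/\e}\ ,$$
with $\mu=\lambda$ or $\overline{\lambda'}$. We have
$$\Lambda^{-1}\mathcal L^{-1}\Lambda-\mathcal L^{-1}=\Lambda^{-1}\mathcal L^{-1}[\Lambda,\mathcal L]\,\mathcal L^{-1}\ .$$
Since $u_0'\in\mathcal S(\R)$, the commutator $[\Lambda,\mathcal L]$ is a differential operator of order at most $s+1$ with coefficients $O(\la x\ra^s)$. It maps $X^{s+1,s}$ to $L^2$. Therefore $\mathcal U-b_S$ extends to a map from $X^s$ to $X^{s+1}$ of norm at most $\delta\e^{-C}$. In particular $\mathcal U$ is bounded on $X^s$, and $\mathcal U\xi=\sum_jg_j\,\mathcal Uh_j$ has the same law as $\xi$.

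\smallskip\noindent\emph{Step 5: conclusion.}
By \eqref{structure} and Step 4, $\delta^{-1}(\tilde A-\mathcal UA^\e)\equiv0$. As $A_0\in X^{s+1}$ and $\sigma_\e\ge\tau$, we can write, on $\Omega$,
$$\tilde A=A_0+\sigma_\e\,\mathcal U\big(\xi+\Phi(\xi)\big)\ ,\qquad \delta^{-1}\Phi\equiv0\ .$$
By Kirszbraun's theorem, followed by the projection onto a ball, $\Phi$ extends to a map from $X^s$ to $X^{s+1}$ with the same supremum and Lipschitz constant. We set $\mathcal T(\xi):=\mathcal U(\xi+\Phi(\xi))$ and apply Lemma \ref{ramer}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
We start with crude bounds. Consider a solution whose initial amplitude has $X^s$ norm at most $2/\e$. Conservation of mass and energy, the inequality $\|\psi\|_{L^4}^4\le\|\psi\|_{L^2}^3\|\partial_x\psi\|_{L^2}$, and $|\frac d{dt}\|x\psi\|_{L^2}|\le\|\e\partial_x\psi\|_{L^2}$ give $\|\psi(t)\|_{X^{0,1}}\le\e^{-C}$. In particular $\int_{x_1}^\infty|\psi(t)|\le\e/4$ for $x_1=\e^{-C'}$, so that $|v^\e_+(t,x_1)|\le\e$. In view of \eqref{monotone}, there is $n$ such that all these solutions satisfy
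$$Z(\psi)\le\e^{-n}\ ,\qquad |v_+^\e(t,x,\cdot)|\le\e^{-n}\ \text{ on a fixed neighbourhood of }K\ .$$
The gradient of a subharmonic function is controlled in $L^1_{\rm loc}$ by its supremum norm. Hence
\begin{equation}\label{shift}
\int_K|v_+^\e(t,x,\lambda'-\delta)-v_+^\e(t,x,\lambda')|\,d\lambda'\le C\delta\e^{-n}\ .
\end{equation}

Let $\lambda'\in K$ and $\lambda=\lambda'-\delta$. By Lemma \ref{anticonc}, we can choose $N$ so that $\P(\xi\notin\Omega)\le\e^{n+2}$. We then choose $\delta=\tau^{N'}$, with $N'$ so large that $\delta\tau^{-C}\le\e^{n+2}$ in Lemma \ref{invariance}. Consider $\min(Z,\e^{-n})$ as a function of $\xi$. Its mean changes by at most $\e^2$ when it is composed with $\mathcal T$. The complement of $\Omega$ contributes at most $\e^2$ to this change. On $\Omega$ the truncation is inactive, both for $\psi$ and for $\tilde\psi$. Therefore
$$\E\big[{\bf 1}_\Omega\,(Z(\tilde\psi)-Z(\psi))\big]\le2\e^2\ .$$
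Since $|\log|\chi||\le C|\log\tau|$, Lemma \ref{increase} yields
$$\E\min\big(1,d^\e(t,x,\lambda')\big)\le C\e|\log\tau|+\E\big[{\bf 1}_{\|A^\e\|_{X^s}\le1/\e}\,|v_+^\e(t,x,\lambda)-v_+^\e(t,x,\lambda')|\big]\ .$$
We integrate over $\lambda'\in K$ and use \eqref{shift}. \qed

\section{Proof of Theorems \ref{main} and \ref{formula} and of Corollary \ref{baire}}\label{proofs}

Formula \eqref{ZD} is our definition of $ZD$, and property (1) was proved in section \ref{var}.

We first prove property (3). Let $\alpha_j$, $V_{y,j}$ and a maximizer $f_j$ correspond to $(A_j,u_{0,j})$. By \eqref{thouless} and dominated convergence, $\alpha_j\to\alpha$ and $V_{y,j}\to V_y$ in $L^1_{\rm loc}$. Lemma \ref{criterion} applies with
$$v_+^j=v_{f_j}\ ,\quad v_-^j=v_{1-f_j}\ ,\quad M^j_\pm=\mathcal M(v_\pm^j)\ ,\quad w^j=|v_{f_j}-\im\theta-V_{y,j}|\ .$$
It shows that $M(t,x)$ converges for every $x$, which gives (3). In particular $M(t,x)$ is a measurable function of $\xi$.

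We turn to property (2). Set $M^\e(t,x):=\int_x^\infty|\psi^\e(t,y)|^2dy$. Fix $(t,x)$, and let $\e$ run through a sequence with $\sum\e|\log\tau|<\infty$. By Lemma \ref{anticonc}, the Borel--Cantelli lemma and Fubini's theorem, almost surely the conclusions of Lemma \ref{time0} hold for almost every $\lambda$. By Proposition \ref{key}, almost surely $d^\e(t,x,\lambda)\to0$ for almost every $\lambda$. Fix such a $\xi$.

Since $\alpha^\e\le v_\pm^\e\le0$ and $\alpha^\e\to\alpha$ almost everywhere, all these subharmonic functions are relatively compact in $L^1_{\rm loc}$. So the above limits hold in $L^1_{\rm loc}$. In particular,
$$v^\e_+(t,x)+v_-^\e(t,x)=\alpha^\e+d^\e(t,x)\to\alpha\ .$$
By \eqref{mass} and the conservation of mass, condition (1) of Lemma \ref{criterion} holds with $M_+=M^\e(t,x)$ and $M_-=\|A^\e\|_{L^2}^2-M^\e(t,x)$.

To check condition (2), let $T(\lambda)$ be the transfer matrix of \eqref{lax} from $(0,y)$ to $(t,x)$. It is entire, so $w^\e:=\e\log\|T\|$ is subharmonic. This is the remark used for Lyapunov exponents in \cite{CS83}, applied here between two different times. Put
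$$r_\pm:=|\phi^\pm(t,x)|/|\phi^\pm(0,y)|\ .$$
Decomposing vectors along $\phi^\pm(0,y)$, we find
$$\max(r_+,r_-)\le\|T\|\le2\,\|P_\lambda(0,y)\|\max(r_+,r_-)\ .$$
On the other hand, in $L^1_{\rm loc}$,
\begin{gather*}
\e\log(r_+r_-)=d^\e(t,x)-d^\e(0,y)\to0\ ,\\
\e\log r_+-\big(v_+^\e(t,x)-\im\theta-V_y\big)\to0\ .
\end{gather*}
Hence $w^\e-|v_+^\e(t,x)-\im\theta-V_y|\to0$, which is condition (2).

Lemma \ref{criterion} gives $M^\e(t,x)\to M(t,x)$. Almost surely this holds for all rational $x$. The functions $M^\e(t,\cdot)$ are monotone, $M(t,\cdot)$ is continuous, and the limits at $\pm\infty$ converge. So the convergence is uniform in $x$. Since $\e\log\tau\to0$, every sequence $\e\to0$ has a subsequence with $\sum\e|\log\tau|<\infty$. This gives convergence in probability and proves Theorem \ref{main}.

We have $|M^\e-M|\le C(1+\|\xi\|_{L^2}^2)$. By dominated convergence,
\begin{equation}\label{L1}
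\E\iint e^{-|t|-|x|}\,|M^\e(t,x)-M(t,x)|\,dt\,dx\to0\ .
\end{equation}
The local conservation of mass reads $\e\im(\overline{\psi^\e}\partial_x\psi^\e)=\partial_tM^\e$. As $M=-\partial_xQ$, this completes the proof of Theorem \ref{formula}.

\medskip
It remains to prove Corollary \ref{baire}. For $A\in X^3$, let $I_\e(A)$ be the double integral in \eqref{L1} for the amplitude $A^\e=A$. By property (3) and the continuity of the flow, $I_\e$ is continuous on $X^3$. Hence
$$O_n:=\bigcup_{\e<1/n}\{A\in X^3: I_\e(A)<1/n\}$$
is open. Let $A_0\in\mathcal S(\R)$ and $s\ge3$. Applying \eqref{L1} with $\sigma_\e=1$, and recalling that the law of $\xi$ has full support, we see that $O_n$ meets every ball of $X^s$ centred at $A_0$. Since $\mathcal S(\R)$ is dense in $X^s$, so does $O_n\cap\mathcal S(\R)$. The norms of the spaces $X^s$ define the topology of $\mathcal S(\R)$, so $O_n\cap\mathcal S(\R)$ is open and dense there. Baire's theorem concludes the proof.

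\section{A special case and the lack of pressure}\label{special}

In this section we solve the variational problem for a nondecreasing initial velocity, and we compare the result with system \eqref{Euler}.

\begin{proof}[Proof of Corollary \ref{frozen}]
In both cases of the statement, $tu_0$ is nondecreasing. Let $y_0$ be the unique solution of $y_0+tu_0(y_0)=x$, and take $f={\bf 1}_{y>y_0}$. Then $v_f=V_{y_0}+\eta y_0$, and the gradient \eqref{gradient} at $z=(y,\eta)$ equals
$$\int_{y_0}^yk(y',\zeta(z))\,dy'+\eta\,t\,\big(u_0(y)-u_0(y_0)\big)\ .$$
This is nonnegative where $f=1$ and nonpositive where $f=0$. By concavity, $f$ is a maximizer. Hence $M(t,x)=\int_{y_0}^\infty|A(y)|^2dy$, which is the claim.
\end{proof}

Take now $S=0$ and $A_0=1/\cosh x$. Without noise, this analytic datum gives a solution which, for short times, stays bounded and follows \eqref{Euler}, see \cite{KMM03, Th08}. Its limit density satisfies
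$$\partial_t^2\rho(0)=-\frac12\,\partial_x^2\big(A_0^4\big)\not\equiv0\ ,$$
so it focuses. By Corollary \ref{frozen}, a noise of size $e^{-1/\sqrt\e}$ suppresses this motion completely, and the limit density is $A_0^2$ at all times. On the other hand, by Gronwall's lemma, a noise of size $e^{-c/\e}$ remains negligible on a short time interval. So the last condition in \eqref{data} cannot be dropped.

\begin{remark}
\begin{enumerate}
\item Solutions of \eqref{NLS} satisfy
$$\partial_t^2|\psi^\e|^2=\partial_x^2\Big(|\e\partial_x\psi^\e|^2-\frac12|\psi^\e|^4-\frac{\e^2}4\partial_x^2|\psi^\e|^2\Big)\ .$$
For $S=0$ the first term in the bracket is negligible at $t=0$, while the left side tends to $0$ by Corollary \ref{frozen}. In this weak sense, oscillations appear at once and cancel the focusing pressure. The same balance between kinetic and potential energy was measured in the simulations of \cite{AZ15}.
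\item Free transport does not hold for general $u_0$. If two sets of positive mass have exchanged their order across $x$ under $y\mapsto y+tu_0(y)$, the choice $f={\bf 1}_{y+tu_0(y)>x}$ makes the second term of \eqref{F} positive. The first inequality in \eqref{free} is then strict. However, \eqref{free} shows that free transport is always recovered at large times: as $t\to+\infty$, the density $t\,ZD[A,u_0](t,t\,\cdot)$ converges weakly to the image of $|A(y)|^2dy$ under $u_0$.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{APT04} M.~J.~Ablowitz, B.~Prinari, A.~D.~Trubatch, \emph{Discrete and continuous nonlinear Schr\"odinger systems}, Cambridge University Press, 2004.

\bibitem{AZ15} D.~S.~Agafontsev, V.~E.~Zakharov, \emph{Integrable turbulence and formation of rogue waves}, Nonlinearity 28 (2015).

\bibitem{Ba24} R.~Badreddine, \emph{Zero-dispersion limit of the Calogero--Moser derivative NLS equation}, SIAM J. Math. Anal. 56 (2024).

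\bibitem{BT13} M.~Bertola, A.~Tovbis, \emph{Universality for the focusing nonlinear Schr\"odinger equation at the gradient catastrophe point: rational breathers and poles of the tritronqu\'ee solution to Painlev\'e I}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{BGGM24} E.~Blackstone, L.~Gassot, P.~G\'erard, P.~D.~Miller, \emph{The Benjamin--Ono equation in the zero-dispersion limit for rational initial data: generation of dispersive shock waves}, arXiv:2410.17405.

\bibitem{Ca03} T.~Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{Ch25} X.~Chen, \emph{Explicit formula for the Benjamin--Ono equation with square integrable and real valued initial data and applications to the zero dispersion limit}, Pure Appl. Anal. 7 (2025).

\bibitem{CM02} S.~R.~Clarke, P.~D.~Miller, \emph{On the semi-classical limit for the focusing nonlinear Schr\"odinger equation: sensitivity to analytic properties of the initial data}, Proc. R. Soc. Lond. A 458 (2002).

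\bibitem{CS83} W.~Craig, B.~Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. 50 (1983).

\bibitem{EK05} G.~A.~El, A.~M.~Kamchatnov, \emph{Kinetic equation for a dense soliton gas}, Phys. Rev. Lett. 95 (2005), 204101.

\bibitem{ET20} G.~A.~El, A.~Tovbis, \emph{Spectral theory of soliton and breather gases for the focusing nonlinear Schr\"odinger equation}, Phys. Rev. E 101 (2020), 052207.

\bibitem{GGM26} L.~Gassot, P.~G\'erard, P.~D.~Miller, \emph{An explicit formula for the solution of the Benjamin--Ono equation and its applications}, arXiv:2610.00770.

\bibitem{Ge19} A.~Gelash, D.~Agafontsev, V.~Zakharov, G.~El, S.~Randoux, P.~Suret, \emph{Bound state soliton gas dynamics underlying the spontaneous modulational instability}, Phys. Rev. Lett. 123 (2019), 234102.

\bibitem{G93} P.~G\'erard, \emph{Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire}, S\'eminaire EDP 1992--1993, \'Ecole Polytechnique.

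\bibitem{G23} P.~G\'erard, \emph{The zero dispersion limit for the Benjamin--Ono equation on the line}, arXiv:2307.12768.

\bibitem{GH26} P.~G\'erard, J.~He, \emph{An explicit formula for the Benjamin--Ono hierarchy with applications to traveling waves and zero-dispersion limits}, arXiv:2604.20464.

\bibitem{Ha06} M.~Hager, \emph{Instabilit\'e spectrale semiclassique d'op\'erateurs non-autoadjoints II}, Ann. Henri Poincar\'e 7 (2006).

\bibitem{HK21} N.~Hatzizisis, S.~Kamvissis, \emph{Semiclassical WKB problem for the non-self-adjoint Dirac operator with a decaying potential}, J. Math. Phys. 62 (2021).

\bibitem{Ho94} L.~H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{HD24} F.~H\"ubner, B.~Doyon, \emph{A new quadrature for the generalized hydrodynamics equation and absence of shocks in the Lieb--Liniger model}, preprint, 2024.

\bibitem{JM14} R.~Jenkins, K.~D.~T.-R.~McLaughlin, \emph{Semiclassical limit of focusing NLS for a family of square barrier initial data}, Comm. Pure Appl. Math. 67 (2014).

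\bibitem{JLM99} S.~Jin, C.~D.~Levermore, D.~W.~McLaughlin, \emph{The semiclassical limit of the defocusing NLS hierarchy}, Comm. Pure Appl. Math. 52 (1999).

\bibitem{KMM03} S.~Kamvissis, K.~D.~T.-R.~McLaughlin, P.~D.~Miller, \emph{Semiclassical soliton ensembles for the focusing nonlinear Schr\"odinger equation}, Ann. of Math. Stud. 154, Princeton, 2003.

\bibitem{KT21} A.~Kuijlaars, A.~Tovbis, \emph{On minimal energy solutions to certain classes of integral equations related to soliton gases for integrable systems}, Nonlinearity 34 (2021).

\bibitem{LL83} P.~D.~Lax, C.~D.~Levermore, \emph{The small dispersion limit of the Korteweg--de Vries equation I, II, III}, Comm. Pure Appl. Math. 36 (1983).

\bibitem{Ma25} O.~M{\ae}hlen, \emph{The zero-dispersion limit for the Benjamin--Ono equation on the circle}, arXiv:2509.14134.

\bibitem{MS91} V.~B.~Matveev, M.~A.~Salle, \emph{Darboux transformations and solitons}, Springer, 1991.

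\bibitem{Me05} G.~M\'etivier, \emph{Remarks on the well-posedness of the nonlinear Cauchy problem}, Contemp. Math. 368 (2005).

\bibitem{Ra74} R.~Ramer, \emph{On nonlinear transformations of Gaussian measures}, J. Funct. Anal. 15 (1974).

\bibitem{Th08} L.~Thomann, \emph{Instabilities for supercritical Schr\"odinger equations in analytic manifolds}, J. Differential Equations 245 (2008).

\bibitem{TVZ04} A.~Tovbis, S.~Venakides, X.~Zhou, \emph{On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{ZS72} V.~E.~Zakharov, A.~B.~Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Phys. JETP 34 (1972).

\end{thebibliography}

\end{document}
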